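\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[tm]{Definition}
\newtheorem{rmk}[tm]{Remark}
\newtheorem{ex}[tm]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\DR}{DR}
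\DeclareMathOperator{\Ker}{Ker}

\title{The Lefschetz hyperplane theorem\\ and the top perversity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an arbitrary map to a space of forms of large degree, we give a sharp
bound on the set of points whose evaluation hyperplanes violate the
Lefschetz theorem. It is half of the bound given by perverse sheaves.
It implies that Nori's connectivity theorem is local: it holds with
coefficients in any sheaf, on any finite dimensional locally compact space
mapping to projective space.
\end{abstract}

\tableofcontents

\section{Introduction}
In this paper we prove a Lefschetz hyperplane theorem whose range is governed
by the top perversity rather than by the middle one. The results are
collected in \S\ref{results}. They concern complete intersections, arbitrary
maps and variations of Hodge structure. Here we discuss hypersurfaces, smooth
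maps and constant coefficients.

Let $E$ be the space of forms of degree $d$ on $\PP^N$, and let $T\to E$,
$t\mapsto f_t$, be a smooth map of varieties. For a subset $X\subseteq\PP^N$
put
\[
Y=\{(x,t)\in X\times T \mid f_t(x)=0\}.
\]
This space has two families of fibers: the hypersurface sections
$Y_t\subseteq X$, and the hyperplane sections $T_x\subseteq T$.

The first family is the subject of \cite{dcm}. There de Cataldo and
Migliorini show that, on an affine variety and with coefficients in any
constructible complex, the kernels of the restrictions to general linear
sections form the middle perverse filtration. For $X$ smooth of dimension
$n+1$, the underlying Lefschetz theorem says that $H^k(X,Y_t)=0$ for
$k\le n$. Nori \cite{nori} discovered that the total space does twice as
well: if $X$ is smooth and projective and $d\gg0$, then
\begin{equation}\label{nori}
H^k(X\times T,Y;\Q)=0\qquad\text{for } k\le 2n.
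\end{equation}
The Lefschetz theorem has an explanation in sheaf theory, which accounts for
its validity with general coefficients. Nori's proof of (\ref{nori}) instead
uses the Hodge theory of $X\times T$ and Serre vanishing on $X$. One would
like to know whether a statement about sheaves lies behind it.

We show that there is such a statement, and that it concerns the second
family of fibers. In the present setting our main result reads
\begin{equation}\label{main}
\dim\,\{x\in\PP^N \mid H^k(T,T_x;\Q)\neq0\}\;\le\;\frac{k+1}{2}
\qquad\text{for all } k<d.
\end{equation}
The theory of perverse sheaves bounds the set of all hyperplanes which are
exceptional in degree $k$, and the bound is about $k$; see Raskin and Smith
\cite{rs}. That is a support condition for the middle perversity, whereas
(\ref{main}) is one for the top perversity. Both the bound and the condition
$k<d$ are sharp.

No variety $X$ appears in (\ref{main}), so one may choose $X$ and the
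coefficients afterwards. For example, let $X\subseteq\PP^N$ be any
topological submanifold and let $\LL$ be any local system of rational vector
spaces on it. Then
\begin{equation}\label{top}
H^k(X\times T,Y;\LL)=0\qquad\text{for } k\le\dim_{\mathbb R}X-2,\quad k<d.
\end{equation}
Thus $X$ may be an open variety, a ball, the link of an isolated singularity
or a real locus, and $\LL$ need not carry any Hodge structure. There is also
a version for singular spaces, arbitrary sheaves and maps with large fibers
(Theorem \ref{glob}).

The smoothness of $T\to E$ can be dropped as well. For an arbitrary map, the
condition on $d$ is corrected by the defect of semismallness, and the bound
on the dimension is unchanged (Theorem \ref{loc}). As applications we obtain
Green's bound $d-3$ on the codimension of Noether--Lefschetz loci for every
smooth projective threefold, a vanishing theorem for the local systems
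occurring in the flag spectral sequence of \cite{dcm}, and an estimate for
numbers of points over finite fields.

The proof of (\ref{main}) goes as follows. Along a subvariety $Z$ of
$\PP^N$, the first nonzero group $H^k(T,T_x)$ is generically a variation of
mixed Hodge structure, over which we have no control. We use only the top
Hodge bundle of its part of lowest weight. This bundle satisfies a vanishing
theorem of Koll\'ar type, however badly the variation is ramified. On the
other hand, the differential forms on $T$ which vanish on $T_x$ are built
from negative bundles on $Z$. This bounds the Hodge types from above, while
the weights bound them from below.

The method needs Hodge theory and coefficients of characteristic zero. It
does not prove Nori's conjecture on Chow groups, and for the top perverse
filtration it gives one inclusion only (Theorem \ref{filt}).

The paper owes much to \cite{nori}. The comparison of the Hodge filtration
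with the filtration by the degree of forms, the appeal to Hodge symmetry and
the exact sequence in \S\ref{forms} all come from there; see \cite{brogan}
for an account using $D$-modules. Paranjape \cite{par} and Nagel \cite{nagel}
made (\ref{nori}) effective, with bounds involving the regularity of the
sheaves $\Omega^i_X$. Voisin \cite{voisin} and Asakura and Saito \cite{as}
treated projective space, and Otwinowska \cite{otw} treated families of
positive codimension for $d\gg0$. The use of regularity for syzygy bundles
is due to Green \cite{green}. The positivity we need was found by Koll\'ar
\cite{kollar} and established in general by Saito \cite{sk}, Suh \cite{suh}
and Wu \cite{wu}.

\section{Notation}
Varieties are reduced, separated and of finite type over $\C$. Sheaves of
$\Q$-vector spaces are taken in the classical topology, and coherent sheaves
in the Zariski topology. Local systems have finite rank. We write $\DD$ for
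Verdier duality, and we omit Tate twists where they play no role.

The dimension of a locally compact Hausdorff space $M$ is the least $\mu$
such that $H^i_c(M,\cF)=0$ for all $i>\mu$ and all sheaves $\cF$ of
$\Q$-vector spaces. For a manifold this is the real dimension. For a variety
$Z$, the symbol $\dim Z$ always means the complex dimension. Our reference
for sheaf theory is \cite{ks}.

We fix positive integers $d_1,\dots,d_h$, with $h\geq 1$, and put
\[
d=\min_i d_i,\qquad \cE=\bigoplus_i\cO_{\PP^N}(d_i),\qquad E=H^0(\PP^N,\cE).
\]
For $x\in\PP^N$, the sections vanishing at $x$ form a subspace
$E_x\subseteq E$ of codimension $h$. These are the fibers of the syzygy
bundle $\cS=\Ker(E\otimes\cO\to\cE)$.

We fix a map $\pi:T\to E$ from a nonempty variety of dimension $\tau$, and
put $T_x=\pi^{-1}E_x$. The \emph{excess} of $\pi$ is
\[
e=\dim(T\times_ET)+\dim E-2\tau .
\]
It differs from the defect of semismallness $\dim(T\times_ET)-\tau$ by
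$\dim E-\tau$. If $\pi$ is flat, then $e=0$. If $\pi$ has finite fibers,
then $e$ is the codimension of its image.

A local system $\V$ on $T$ has \emph{level} $\le\lambda$ if there is a
stratification of $T$ on each stratum of which $\V$ underlies a polarizable
integral variation of Hodge structure, all of whose types $(p,q)$ satisfy
$|p-q|\le\lambda$. The dual then has the same property. We fix such a $\V$.
The main case is $\V=\Q$ and $\lambda=0$.

\section{The defect of the Lefschetz theorem}

\subsection{The Gysin map}
Let $\mathcal Y=\{(x,f)\mid f(x)=0\}\subseteq\PP^N\times E$, and let $J$ be
the derived direct image of the constant sheaf from the complement of
$\mathcal Y$. Since $\mathcal Y$ is smooth of codimension $h$, there is a
distinguished triangle
\begin{equation}\label{tri}
\Q_{\mathcal Y}[-2h]\longrightarrow\Q_{\PP^N\times E}\longrightarrow J
\stackrel{+}{\longrightarrow}.
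\end{equation}

Let $M$ be a locally compact Hausdorff space of finite dimension $\mu$, let
$g:M\to\PP^N$ be continuous and let $\cF$ be a sheaf on $M$. Denote by
$Y\subseteq M\times T$ and $J_M$ the inverse images of $\mathcal Y$ and $J$
under $g\times\pi$. The triangle (\ref{tri}) yields Gysin maps
\begin{equation}\label{gys}
H_c^{i-2h}(Y,\cF\boxtimes\V)\longrightarrow H_c^i(M\times T,\cF\boxtimes\V).
\end{equation}

\begin{defi}(\textbf{Defect groups})
We put
\[
\Def^k(M,\cF)=H_c^{\mu+2\tau-k}\bigl(M\times T,(\cF\boxtimes\V)\otimes J_M\bigr).
\]
When $M=\{x\}$ and $\cF=\Q$, we write $\Def^k_x$, or $\Def_x^k(T)$.
\end{defi}

The defect groups vanish for all $k\le\nu$ if and only if (\ref{gys}) is
bijective for $i>\mu+2\tau-\nu$ and surjective for $i=\mu+2\tau-\nu$.

\subsection{The defect complex}
Let $p:\PP^N\times T\to\PP^N$ be the projection. The complex
\[
\cC=Rp_!\bigl((\Q\boxtimes\V)\otimes J_{\PP^N}\bigr)
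\]
is bounded and algebraically constructible. Base change and the projection
formula for $Rp_!$ give
\begin{equation}\label{bc}
\Def^k_x=\cH^{2\tau-k}(\cC)_x,\qquad
\Def^k(M,\cF)=H_c^{\mu+2\tau-k}(M,\cF\otimes g^*\cC).
\end{equation}
In particular, the \emph{exceptional locus}
\[
Z^k(T)=\{x\in\PP^N\mid \Def^k_x(T)\ne0\}
\]
is a constructible set.

\subsection{The transverse case}\label{transv}
We say that $Y$ is \emph{cut out transversally} if, near each of its points,
the map $M\times T\to\C^h$ given by its equations is topologically the
projection from a product. This holds if $\pi$ is smooth, and the product
structure can then be chosen over $M$. It also holds if $M$, $T$ and $g$ are
differentiable and the equations are submersive along $Y$.

In this case $J_M=Ru_*\Q$, where $u$ is the inclusion of the complement of
$Y$. Suppose moreover that $M$ is a manifold with orientation sheaf $o_M$,
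that $T$ is smooth and connected, and that $\LL$ is a local system on $M$.
Duality exchanges $Ru_*$ and $u_!$, so that
\begin{equation}\label{dual}
\Def^k(M,\LL^\vee\otimes o_M)^\vee=H^k(M\times T,Y;\LL\boxtimes\V^\vee).
\end{equation}
For $M=\{x\}$ this identifies $(\Def^k_x)^\vee$ with $H^k(T,T_x;\V^\vee)$.

\section{Results}\label{results}
The local theorem comes first. The other statements are deduced from it.

\subsection{The local theorem}

\begin{tm}\label{loc}{\rm(\textbf{Dimension of the exceptional loci})}
Let $\pi:T\to E$ be any map of varieties, of excess $e$, and let $\V$ be a
local system on $T$ of level $\le\lambda$. For every integer $k<d-e$,
\[
\dim Z^k(T)\;\le\;h+\frac{k-1+\lambda}{2}.
\]
In particular, $Z^k(T)$ is empty if the right-hand side is negative.
\end{tm}

By \S\ref{transv}, the inequality (\ref{main}) is a special case.

\subsection{The global theorems}

\begin{tm}\label{glob}{\rm(\textbf{Connectivity for arbitrary spaces and sheaves})}
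Let $\pi$ and $\V$ be as above. Let $M$ be a locally compact Hausdorff space
of dimension $\mu$, and let $g:M\to\PP^N$ be a continuous map whose fibers
have dimension $\le\varphi$. For every sheaf $\cF$ on $M$,
\[
\Def^k(M,\cF)=0\qquad\text{for }\;
k\le\nu:=\min\{\mu-\varphi-2h-\lambda,\;d-e-1\}.
\]
\end{tm}

\begin{tm}\label{man}{\rm(\textbf{Connectivity for manifolds})}
In the situation of Theorem \ref{glob}, assume that $M$ is a topological
manifold, that $T$ is smooth and connected, and that $Y$ is cut out
transversally. For every local system $\LL$ on $M$,
\[
H^k(M\times T,Y;\LL\boxtimes\V)=0\qquad\text{for } k\le\nu .
\]
\end{tm}

\begin{rmk}
This contains (\ref{nori}) and (\ref{top}). If $M$ is a smooth variety of
dimension $m$, if $g$ is an algebraic map with fibers of complex dimension
$\le r$, if $\pi$ is smooth and if $\V=\Q$, then the range is
$k\le 2(m-r-h)$, $k<d$. The map $g$ need not be proper.
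\end{rmk}

\subsection{The top perverse filtration}
Let $X\subseteq\PP^N$ be a locally closed subvariety and let $K$ be a bounded
constructible complex on $X$. By the top perversity we mean the
$t$-structure dual to the standard one. Its truncations are
\[
{}^t\tau_{\le r}K=\DD\,\tau_{\ge-r}\,\DD K,\qquad
{}^t\tau_{\ge r}K=\DD\,\tau_{\le-r}\,\DD K .
\]
Thus $K={}^t\tau_{\ge r}K$ if and only if the costalks of $K$ at all points
lie in degrees $\ge r$. We denote inverse images of $K$ by the same letter.

\begin{tm}\label{filt}{\rm(\textbf{Restriction to the total space})}
Assume that $\pi$ is smooth and that $d>2(\dim X-h)$.
\begin{enumerate}
\item[(i)] If $K={}^t\tau_{\ge r}K$, then $H^k(X\times T,Y;K)=0$ for
$k\le r-2h$.
\item[(ii)] For every $K$ and $k$,
\[
\Ker\{H^k(X,K)\to H^k(Y,K)\}\;\subseteq\;
\operatorname{Im}\{H^k(X,{}^t\tau_{\le k+2h-1}K)\to H^k(X,K)\}.
\]
\end{enumerate}
\end{tm}

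\begin{rmk}
For $X$ affine, \cite[Theorem 4.1.1]{dcm} identifies the kernel of the
restriction to one general linear section of codimension $h$ with the image
of $H^k(X,{}^{\mathfrak p}\tau_{\le k+h-1}K)$, where $\mathfrak p$ is the
middle perversity. In (ii), complex dimensions are replaced by real ones,
both in the perversity and in the shift.
\end{rmk}

\section{Preparatory material}

\subsection{Results from Hodge theory}\label{hodge}
We use Saito's algebraic mixed Hodge modules \cite{mhp,mhm}. Their derived
categories have the usual functors, which lift those on constructible
complexes. The functors $f_*$ and $f^!$ preserve lower bounds on weights. A
mixed Hodge module whose underlying perverse sheaf is a shifted local system
is a variation of mixed Hodge structure, with polarizable graded pieces and
quasi-unipotent local monodromies.

For a complex $\cM$ of mixed Hodge modules on a smooth variety,
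$(\DR\cM,F)$ denotes the filtered algebraic de Rham complex. We normalize it
so that a variation $\U$, placed in degree $0$ and with filtered bundle
$(\mathcal U,F)$, has
$F^p\DR\U=\Omega^\bullet\otimes F^{p-\bullet}\mathcal U$.

If $\U$ is polarizable and has unipotent monodromy along a simple normal
crossing divisor, then $\overline{\mathcal U}$ denotes Deligne's canonical
extension. The Hodge filtration extends to it by subbundles, compatibly with
duals and tensor products.

\begin{tm}\label{kol}{\rm(\textbf{Vanishing for the top Hodge bundle})}
Let $X$ be smooth, projective and connected, and let $D\subseteq X$ be a
simple normal crossing divisor. Let $\W\neq 0$ be a polarizable variation of
Hodge structure on $X\setminus D$, with unipotent monodromy along $D$. Put
$S=F^a\overline{\mathcal W}$, where $a$ is the largest index for which this
bundle is nonzero. If $A$ is a nef and big line bundle, then
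\[
H^i(X,\omega_X\otimes S\otimes A)=0\qquad\text{for } i>0.
\]
\end{tm}
\begin{proof}
The bundle $\omega_X\otimes S$ is the first nonzero step of the filtration
of the pure Hodge module extending $\W$; see \cite[\S4]{wu}. Hence this is
\cite[Theorem 1.2]{wu}. See also \cite{sk,suh}.
\end{proof}

\begin{lm}\label{naive}
Let $V$ be smooth and quasi-projective, let $i:\Sigma\to V$ be a closed
subvariety and let $\cM$ be a complex of mixed Hodge modules on $V$. Then
$F^pH^j_\Sigma(V,\cM)$ is contained in the image of
$H^j_\Sigma(V,F^p\DR\cM)$.
\end{lm}
\begin{proof}
Put $\cM'=i_*i^!\cM$ and let $\iota:V\to\overline V$ be a smooth projective
compactification. By the construction of the direct image to a point,
$F^pH^j_\Sigma(V,\cM)$ is the image of
$H^j(\overline V,F^p\DR\iota_*\cM')$. The complex $F^p\DR\cM'$ is acyclic
outside $\Sigma$. Restriction and adjunction therefore give maps
\[
H^j(\overline V,F^p\DR\iota_*\cM')\to H^j(V,F^p\DR\cM')
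=H^j_\Sigma(V,F^p\DR\cM')\to H^j_\Sigma(V,F^p\DR\cM),
\]
which are compatible with the maps to $H^j_\Sigma(V,\cM)\otimes\C$.
\end{proof}

\begin{lm}\label{log}
Let $V$ be smooth, let $D\subseteq V$ be a simple normal crossing divisor
and let $Y\subseteq V$ be a smooth closed subvariety transverse to all strata
of $D$. Let $\U$ be a polarizable variation on $V^\circ=V\setminus D$, with
quasi-unipotent monodromy at infinity and unipotent monodromy along $D$.
Denote the inclusions by $u:V^\circ\setminus Y\to V^\circ$ and
$\iota:V^\circ\to V$. Then $\DR(\iota_*u_!u^*\U)$ is filtered
quasi-isomorphic to
\[
\cK=\Ker\bigl\{\Omega_V^\bullet(\log D)\otimes\overline{\mathcal U}
\longrightarrow
\Omega_Y^\bullet(\log D|_Y)\otimes\overline{\mathcal U}|_Y\bigr\},
\]
by a map which induces the identity of the sheaf $u_!u^*\U_{\C}$ on
$V^\circ$.
\end{lm}
\begin{proof}
There is a triangle
$\iota_*u_!u^*\U\to\iota_*\U\to\iota_*(\U|_{Y\cap V^\circ})$. By
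\cite[Proposition 3.11]{mhm}, the filtered de Rham complexes of the last two
terms are the two logarithmic complexes in the statement.

By transversality, $Y$ is non-characteristic for $\iota_*\U$, so the inverse
image to $Y$ is that of filtered $D$-modules; see \cite[\S3.5]{mhp} and
\cite[Lemma 2.25]{mhm}. By adjunction, a morphism of filtered differential
complexes between the two logarithmic complexes amounts to an endomorphism of
the filtered $D$-module on $Y$. It is therefore determined by its effect on
the local system. Hence the second map of the triangle is the restriction of
forms.

This restriction is surjective on each $F^p$, so its kernel represents the
first term. The resulting isomorphism commutes with the maps to
$\iota_*\U$. The last assertion follows, as $u_!u^*\U$ is a subsheaf of $\U$.
\end{proof}

\subsection{Syzygies}\label{syz}
In \S\ref{syz} and \S\ref{forms}, we take $X$ and $S$ as in Theorem
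\ref{kol} and put $m=\dim X$. We are also given a map $g:X\to\PP^N$ which is
generically finite onto its image. Then $A=g^*\cO(1)$ is nef and big. We
keep the names $\cE$ and $\cS$ for the pull-backs of these bundles.

\begin{lm}\label{reg}
If $i<m$ and $i+w<b$, then
$H^i(X,S^\vee\otimes A^{-b}\otimes\Lambda^w\cS^\vee)=0$.
\end{lm}
\begin{proof}
On $\PP^N$, the sequence $0\to\cS\to E\otimes\cO\to\cE\to0$ shows that
$H^r(\cS(1-r))=0$ for $r>0$. So $\cS$ is $1$-regular, and $\Lambda^w\cS$ is
$w$-regular. It follows that $\Lambda^w\cS$ has a possibly infinite left
resolution whose $r$-th term is a sum of copies of $\cO(-w-r)$; see
\cite[1.8.8--1.8.10]{laz}. All terms are locally free, so the resolution
stays exact on $X$.

By Serre duality, we must show that
$H^{m-i}(X,\omega_X\otimes S\otimes A^b\otimes\Lambda^w\cS)=0$. In view of
the resolution, it is enough that
\[
H^{m-i+r}(X,\omega_X\otimes S\otimes A^{b-w-r})=0\qquad\text{for } 0\le r\le i.
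\]
Here $m-i+r>0$ and $b-w-r>0$, so Theorem \ref{kol} applies.
\end{proof}

\subsection{Relative forms}\label{forms}
Let $T'\to E$ be a smooth map and let $B\subseteq T'$ be a smooth closed
subvariety of codimension $c$. Put $V=X\times T'$ and $\Sigma=X\times B$,
and let $Y\subseteq V$ be the inverse image of $\mathcal Y$. It is smooth
over $X$. Define
\[
\cN^l=\Ker\{\Omega^l_{V/X}\longrightarrow\Omega^l_{Y/X}\}.
\]

\begin{lm}\label{rel}
Let $\mathcal B$ be a vector bundle on $T'$. If $j-c<d$ and
$j-l-c\le m-h$, then
\[
H^{j-l}_\Sigma\bigl(V,\;\cN^l\otimes(S^\vee\boxtimes\mathcal B)\bigr)=0.
\]
\end{lm}
\begin{proof}
The subvariety $Y$ is the zero locus of a regular section of $\cE$. The
differential of this section along $T'$ is the composite of the inclusions of
subbundles
\[
\cE^\vee\longrightarrow E^\vee\otimes\cO_V\longrightarrow\Omega^1_{V/X}.
\]
Its cokernel $\mathcal Q$ is a bundle on $V$ with
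$\mathcal Q|_Y=\Omega^1_{Y/X}$. There are exact sequences
\[
0\to\cS^\vee\to\mathcal Q\to\Omega^1_{T'/E}\to0,
\]
\[
0\to\Ker\{\Omega^l_{V/X}\to\Lambda^l\mathcal Q\}\to\cN^l
\to\mathcal I_Y\otimes\Lambda^l\mathcal Q\to0 .
\]
The first term of the second sequence has a filtration with quotients
$\Lambda^s\cE^\vee\otimes\Lambda^{l-s}\mathcal Q$, for $1\le s\le h$. The
last term is resolved by the Koszul complex, which has
$\Lambda^s\cE^\vee\otimes\Lambda^l\mathcal Q$ in degree $1-s$, for
$1\le s\le h$. We filter the exterior powers of $\mathcal Q$ by means of the
first sequence. It then suffices to show that
\[
H^r_\Sigma\bigl(V,\;(S^\vee\otimes\Lambda^s\cE^\vee\otimes\Lambda^w\cS^\vee)
\boxtimes\mathcal B'\bigr)=0
\]
whenever $1\le s\le h$, $w\le l$, $r\le j-l+s-1$, and $\mathcal B'$ is a
vector bundle on $T'$.

We have $H^{i'}_B(T',\mathcal B')=0$ for $i'<c$. By the K\"unneth formula, we
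are reduced to the vanishing of
\[
H^i(X,S^\vee\otimes\Lambda^s\cE^\vee\otimes\Lambda^w\cS^\vee)
\qquad\text{for } i\le j-l-c+s-1 .
\]
The bundle $\Lambda^s\cE^\vee$ is a sum of line bundles $A^{-b}$ with
$b\ge sd$. The two hypotheses give
\[
i\le m-h+s-1<m,\qquad i+w\le j-c+s-1\le d+s-2<sd .
\]
We conclude by Lemma \ref{reg}.
\end{proof}

\section{Proof of the results}

\subsection{Cohomology with supports}
The following proposition is the main step. Working with supports allows us
to stay inside a variety which is smooth over $E$, although $B$ itself need
not be.

\begin{pr}\label{key}
Let $T'\to E$ be smooth, with $T'$ affine and connected, and let
$B\subseteq T'$ be a smooth closed subvariety of codimension $c$. Let $\V$ be
a polarizable integral variation of Hodge structure on $T'$ whose types
satisfy $|p-q|\le\lambda$. Let $Z\subseteq\PP^N$ be irreducible and closed,
of dimension $m$. If
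\[
k<d-c\qquad\text{and}\qquad k\le2(m-h)-\lambda,
\]
then $H^{k+2c}_B(T',T'_x;\V)=0$ for general $x\in Z$.
\end{pr}

\begin{proof}
Write $H^j(x)=H^j_B(T',T'_x;\V)$. Let $v$ be the weight of $\V$, and let
$(\mathcal V,F)$ be its filtered bundle.

\smallskip\noindent
\emph{Step 1: a pure variation.}
There is a smooth dense open set $Z^\circ\subseteq Z$ over which
$Z^\circ\times T'$, together with $Z^\circ\times B$ and the inverse image of
$\mathcal Y$, is topologically locally trivial \cite{verdier}. The groups
$H^j(x)$ thus form local systems $R^j$ on $Z^\circ$, compatibly with base
change. They are the cohomology sheaves of a complex of mixed Hodge modules,
so they are variations of mixed Hodge structure. Since $T'$ and $T'_x$ are
smooth, the exact sequence
\[
H^{j-1}_{B\cap T'_x}(T'_x,\V)\longrightarrow H^j(x)
\longrightarrow H^j_B(T',\V)
\]
shows that $R^j$ has weights $\ge j-1+v$.

Suppose that the proposition fails. Its hypotheses persist when $k$
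decreases, so we may assume that $j=k+2c$ is the least integer with
$R^j\ne0$. Let $\W\subseteq R^j$ be the lowest nonzero step of the weight
filtration. It is a polarizable variation of Hodge structure. Let $a$ be the
largest integer with $F^a\mathcal W\ne0$. By Hodge symmetry, $2a$ is at least
the weight of $\W$. Hence
\begin{equation}\label{lower}
2a\ge k+2c-1+v .
\end{equation}

Choose a connected finite \'etale cover $X^\circ\to Z^\circ$ on which the
monodromy group of $\W$ is neat, so that its quasi-unipotent elements are
unipotent. Choose a smooth projective compactification $X$ of $X^\circ$
which maps to $Z$ and has a simple normal crossing boundary $D$. Put
$S=F^a\overline{\mathcal W}$. We are now in the setting of \S\ref{forms},
and we use its notation. A superscript $\circ$ denotes restriction to
$X^\circ$.

\smallskip\noindent
\emph{Step 2: a class in $F^0$.}
Put $\U=\W^\vee\boxtimes\V$ and
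$G=H^j_{\Sigma^\circ}(V^\circ,Y^\circ;\U)$. Since $R^i=0$ for $i<j$, the
Leray spectral sequence over $X^\circ$ gives
\[
G=H^0(X^\circ,\W^\vee\otimes R^j).
\]
Let $\alpha\in G$ be the inclusion of $\W$ in $R^j$. Fix $x\in X^\circ$.
Restriction to the fiber is an injective morphism of mixed Hodge structures
\[
G\longrightarrow\operatorname{Hom}(\W_x,H^j(x)).
\]
The image of $\alpha$ lies in $F^0$, because it is itself a morphism of
mixed Hodge structures. By strictness, $\alpha\in F^0G$.

As $Y$ is smooth over $X$, it is transverse to the strata of $D\times T'$.
Moreover $G=H^j_\Sigma(V,\iota_*u_!u^*\U)$ in the notation of Lemma
\ref{log}. By Lemmas \ref{naive} and \ref{log}, the class $\alpha$ is the
image of a class
\[
\widetilde\alpha\in H^j_\Sigma(V,F^0\cK).
\]

\smallskip\noindent
\emph{Step 3: passage to relative forms.}
Divide the two logarithmic complexes defining $\cK$ by the ideals generated
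by $\Omega^1_X(\log D)$, and apply the projection
$\overline{\mathcal W}^\vee\to S^\vee$. This gives a map of complexes
\[
\cK\longrightarrow\cN^\bullet\otimes(S^\vee\boxtimes\mathcal V).
\]
The differential on the right is the connection of $\mathcal V$ along $T'$,
which is $\cO_X$-linear. The projection to $S^\vee$ kills
$F^i\overline{\mathcal W}^\vee$ for $i>-a$. Therefore $F^0\cK$ is mapped into
the subcomplex $\cG^\bullet$ with terms
\[
\cG^l=\cN^l\otimes(S^\vee\boxtimes F^{a-l}\mathcal V).
\]
Restriction to $\{x\}\times T'$ gives a map
\[
H^j_\Sigma(V,\cG^\bullet)\longrightarrow
\operatorname{Hom}(S_x,H^j(x)\otimes\C).
\]
By construction, it sends the image of $\widetilde\alpha$ to the restriction
of $\alpha_x$ to $S_x=F^a\mathcal W_x$. This restriction is injective, and
$S_x\ne0$. Hence $H^j_\Sigma(V,\cG^\bullet)\ne0$.

\smallskip\noindent
\emph{Step 4: conclusion.}
There is thus an index $l$ with $H^{j-l}_\Sigma(V,\cG^l)\ne0$. In particular
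$F^{a-l}\mathcal V\ne0$, so that $2(a-l)\le v+\lambda$. Together with
(\ref{lower}), this gives
\[
2l\ge k+2c-1-\lambda .
\]
On the other hand $j-c=k+c<d$, so Lemma \ref{rel} forces
$j-l-c\ge m-h+1$. In other words,
\[
2l\le 2k+2c-2(m-h)-2 .
\]
The two inequalities imply $k\ge2(m-h)+1-\lambda$, contrary to the
hypothesis.
\end{proof}

\subsection{Proofs of Theorems \ref{loc}, \ref{glob}, \ref{man} and \ref{filt}}

\begin{proof}[Proof of Theorem \ref{loc}]
By generic smoothness and noetherian induction, $T$ has a stratification by
smooth connected affine strata $B$ with the following properties. The
restriction $\V|_B$ underlies a variation as in Proposition \ref{key}. If $c$
is the codimension of $\pi(B)$ in $E$, then there is a linear subspace
$E'\subseteq E$ of dimension $c$ which is complementary to the image of
$d(\pi|_B)$ at every point of $B$.

Fix a stratum $B$. The map
\[
T'=B\times E'\longrightarrow E,\qquad (b,f)\longmapsto\pi(b)+f,
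\]
is smooth, and $B=B\times\{0\}$ has codimension $c$ in $T'$. Extend $\V|_B$
to $T'$ by pull-back. The complex on $B$ which defines $\Def^k_x(B)$ is the
restriction of $Ru_*u^*\V$, where $u:T'\setminus T'_x\to T'$ is the
inclusion. Duality gives
\[
\Def^k_x(B)^\vee=H^{k+2c}_B(T',T'_x;\V^\vee).
\]
We apply Proposition \ref{key} to $\V^\vee$ and to the irreducible components
of the closure of the constructible set $Z^k(B)$. We obtain
\begin{equation}\label{strat}
2\dim Z^k(B)\le 2h+k-1+\lambda\qquad\text{for } k<d-c .
\end{equation}

Write $\dim B=\tau-s$. Since
\[
2(\tau-s)-(\dim E-c)\le\dim(B\times_EB)\le\dim(T\times_ET),
\]
we have $c-2s\le e$. If $k<d-e$, it follows that $k-2s<d-c$, and
(\ref{strat}) applies to $Z^{k-2s}(B)$. Finally, the long exact sequences in
cohomology with compact supports show that $Z^k(T)$ is contained in the union
of the sets $Z^{k-2s}(B)$, taken over all strata. As $s\ge0$, the theorem
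follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{glob}]
Suppose that $k<d-e$ and $\Def^k(M,\cF)\ne0$. By (\ref{bc}) and the
hypercohomology spectral sequence, there is an integer $k'$ such that
\[
H_c^{\mu-k+k'}\bigl(M,\cF\otimes g^*\cH^{2\tau-k'}(\cC)\bigr)\ne0 .
\]
Since $M$ has dimension $\mu$, we have $k'\le k<d-e$. The sheaf occurring
here is supported on $g^{-1}Z$, where $Z$ is the closure of $Z^{k'}(T)$. The
Leray spectral sequence for $Rg_!$ shows that $g^{-1}Z$ has dimension at most
$2\dim Z+\varphi$. By Theorem \ref{loc},
\[
\mu-k+k'\le 2\dim Z+\varphi\le 2h+k'-1+\lambda+\varphi .
\]
Hence $k>\mu-\varphi-2h-\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{man}]
Apply Theorem \ref{glob} to $\cF=\LL^\vee\otimes o_M$ and to $\V^\vee$, and
use (\ref{dual}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{filt}]
We may assume that $T$ is connected. Take $M=X$ and $\V=\Q$. Then
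$\mu=2\dim X$ and $\varphi=\lambda=e=0$, so $\nu=2(\dim X-h)$. By Theorem
\ref{glob},
\[
H^i_c(X\times T,(\cF\boxtimes\Q)\otimes J_X)=0\qquad\text{for } i\ge2\tau+2h
\]
and every sheaf $\cF$ on $X$.

In (i), the complex $\DD K$ lies in degrees $\le-r$. Hence
$(\DD K\boxtimes\Q)\otimes J_X$ has no cohomology with compact supports in
degrees $\ge2\tau+2h-r$. By the local product structure of \S\ref{transv},
this complex is $Ru_*u^*(\DD K\boxtimes\Q)$. Its dual is
$u_!u^*(K\boxtimes\Q)[2\tau]$, and (i) follows.

For (ii), put $K'={}^t\tau_{\ge k+2h}K$. In the sequence
\[
H^k(X,K')\longrightarrow H^k(X\times T,K')\longrightarrow H^k(Y,K'),
\]
the first map is injective because $T$ is nonempty, and the second is
injective by (i). So a class in $H^k(X,K)$ which vanishes on $Y$ maps to zero
in $H^k(X,K')$. It therefore comes from ${}^t\tau_{\le k+2h-1}K$.
\end{proof}

\subsection{Sharpness}
The first two examples rest on one observation. Let $T$ be smooth and let
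$T_x$ be cut out transversally. Suppose that $\Phi\subseteq T_x$ is a
nonempty smooth closed subvariety of codimension $r$, and that
$T_x\setminus\Phi\to T\setminus\Phi$ is a homotopy equivalence. Then
\begin{equation}\label{obs}
H^{2r+1}(T,T_x;\Q)\ne0 .
\end{equation}
Indeed, $H^*(T,T_x)=H^*_\Phi(T,T_x)$, while $H^{2r}_\Phi(T)=0$ and
$H^{2r}_\Phi(T_x)\ne0$.

\begin{ex}(\textbf{The bound on the dimension})
Let $d\ge2$, and let $Z\subseteq\PP^N$ be any smooth connected locally closed
subvariety of dimension $m\ge h$. Let $T$ consist of the pairs
$(f,z)\in E\times Z$ such that $f|_Z$ vanishes at $z$ with surjective
differential. The map $T\to E$ is smooth.

For $x\in Z$, the locus $\Phi=\{z=x\}$ has codimension $m-h$ in $T_x$. Both
$T\setminus\Phi$ and $T_x\setminus\Phi$ are bundles of affine spaces over the
variety of pairs formed by a point $z\ne x$ and a surjective differential at
$z$. By (\ref{obs}), $Z\subseteq Z^k(T)$ for $k=2(m-h)+1$. Thus equality
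holds in Theorem \ref{loc} as soon as $d>k$.
\end{ex}

\begin{ex}(\textbf{The bound on the degree})
We use hypersurfaces containing a line, as in \cite{green,par,voisin}. Let
$h=1$, $N=n+1\ge3$ and $d\ge2n-1$. If $f$ vanishes on a line $\ell$, its
normal derivative is a map $\cO_\ell(1)^n\to\cO_\ell(d)$. Let $T$ consist of
the pairs $(f,\ell)$ for which this map is surjective, and is injective on
global sections. Each of these open conditions can be satisfied: the first
because $n\ge2$, and the second by the monomials $y_0^{d-1-2i}y_1^{2i}$ with
$0\le i<n$.

Injectivity says that $T\to E$ is unramified, so $e=d+1-2n$. Surjectivity
ensures that every $T_x$ is cut out transversally. The locus
$\Phi=\{\ell\ni x\}$ has codimension $n-1$ in $T_x$. Its complements in $T$
and in $T_x$ are bundles of affine spaces over the same variety of lines with
a normal derivative. By (\ref{obs}), $Z^k(T)=\PP^{n+1}$ for $k=2n-1=d-e$. The
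bound of Theorem \ref{loc} would be $n$. So the condition $k<d-e$ cannot be
weakened, for any value of $e$.
\end{ex}

\begin{ex}(\textbf{The level})
Let $h=1$, $M=\PP^{n+1}$, $n\geq 1$ and $d>2n$. Let $T\subseteq E$ be the
set of equations of smooth hypersurfaces, and let $\V$ be the local system of
their primitive cohomology groups. It has level $n$, so Theorem \ref{man}
gives vanishing for $k\le n$. The next group,
$H^{n+1}(M\times T,Y;\V)=H^0(T,\V\otimes\V)$, is nonzero.
\end{ex}

\section{Applications}

\subsection{Noether--Lefschetz loci}

\begin{tm}\label{nl}
Let $X\subseteq\PP^N$ be a smooth connected projective variety of dimension
$n+1\ge2$, and let $h=1$. Let $B\subseteq E$ be a smooth connected locally
closed subvariety of codimension $c<d-n-1$, all of whose members are
transverse to $X$. Then no nonzero element of $H^n(Y_t,\Q)/H^n(X,\Q)$ has a
finite orbit under $\pi_1(B,t)$.

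In particular, let $X$ be any smooth projective threefold. Then every
component of the locus of smooth sections $Y_t$ with Picard number greater
than that of $X$ has codimension at least $d-3$ in $E$.
\end{tm}
\begin{proof}
Let $T\to B$ be a connected finite \'etale cover, so that $e=c$. We have
$n+1\le2n$ and $n+1<d-c$. Theorem \ref{man} gives
$H^{n+1}(X\times T,Y;\Q)=0$. By the Lefschetz theorem, $H^i(X,Y_t)=0$ for
$i\le n$. The Leray spectral sequence over $T$ then shows that
$H^{n+1}(X,Y_t)$ has no nonzero invariants under $\pi_1(T)$. This space
contains $H^n(Y_t)/H^n(X)$, which proves the first statement.

Along a component of the locus in the second statement, an extra divisor
class spreads out over a finite \'etale cover of a smooth dense open subset.
It is nonzero in $H^2(Y_t)/H^2(X)$, because a Hodge class in $H^2(X,\Q)$ is a
divisor class. So the first statement gives $c\ge d-3$.
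\end{proof}

\begin{rmk}
For $X=\PP^3$ this is the explicit Noether--Lefschetz theorem \cite{green},
and the bound is attained. Lopez and Maclean \cite{lm} gave bounds for other
threefolds in terms of invariants of $X$. For a fixed $X$ and $d\gg0$,
asymptotic bounds, which are stronger in higher dimension, are in \cite{otw}.
\end{rmk}

\subsection{The terms of the flag spectral sequence}
Let $X\subseteq\PP^N$ be smooth, connected and affine, of dimension $m$. Let
$\LL$ be any local system on $X$, and let $h=1$. There is a dense open set
$U\subseteq E$ over which the sections $Y_t$ are transverse and the pairs
$(X,Y_t)$ form a locally trivial fibration. By
\cite[Theorems 5.1.1 and 5.1.2]{dcm}, the groups $H^i(X,Y_t;\LL)$ vanish for
$i\ne m$. The remaining group is an $E_1$-term of the flag spectral sequence.
It defines a local system $\mathbb H$ on $U$.

\begin{tm}
Let $T$ be smooth and connected, and let $T\to U$ be a map of excess $e$.
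Then $H^j(T,\mathbb H)=0$ for $j<\min\{m-1,\;d-e-m\}$.
\end{tm}
\begin{proof}
The Leray spectral sequence gives
$H^j(T,\mathbb H)=H^{m+j}(X\times T,Y;\LL)$. Now apply Theorem \ref{man}.
\end{proof}

\subsection{Counting points}

\begin{tm}
Let $T\to E$ be a map of schemes of finite type over $\Z$, whose complex
fiber has dimension $\tau$ and excess $e$. Let $Z\subseteq\PP^N_\Z$ be an
integral closed subscheme, flat of relative dimension $m=h+n$, with $n\ge0$
and $2n<d-e$. There are a dense open subscheme $Z^\circ\subseteq Z$ and a
constant $C$ such that, for every finite field $\mathbb F_q$ and every
$x\in Z^\circ(\mathbb F_q)$,
\[
\bigl|\,\#T_x(\mathbb F_q)-q^{-h}\,\#T(\mathbb F_q)\,\bigr|
\le C\,q^{\tau-h-n}.
\]
\end{tm}
\begin{proof}
Form the complex $\cC$ over $\Z[1/\ell]$, with $\V=\Q_\ell$. By Theorem
\ref{loc} and the comparison with classical cohomology, the sheaves
$\cH^i(\cC)$ with $i\ge2\tau-2n$ vanish at the generic point of $Z$. Being
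constructible, they vanish on a dense open subscheme $Z^\circ$.

The trace of Frobenius on $\cC_x$ is
$\#T(\mathbb F_q)-q^h\,\#T_x(\mathbb F_q)$. The stalk $\cH^i(\cC)_x$ lies in
an exact sequence between $H^i_c(T)$ and $H_c^{i+1-2h}(T_x)(-h)$, taken over
$\overline{\mathbb F}_q$. By \cite[3.3.1]{weil} it has weights $\le i+1$.
For $x\in Z^\circ$, all the weights of $\cC_x$ are therefore
$\le2\tau-2n$. The stalks have bounded rank, and the estimate follows.
\end{proof}

\begin{rmk}
The relative error is $q^{-n}$. For $T$ open in $E$, computing the variance
over $x\in Z(\mathbb F_q)$ gives only $q^{-n/2}$, and only on average.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{as} M. Asakura, S. Saito, Generalized Jacobian rings for open
complete intersections, Math. Nachr. 279 (2006).

\bibitem{brogan} D. Brogan, Nori's connectivity theorem from the perspective
of $D$-modules, arXiv:2209.13683.

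\bibitem{dcm} M. A. de Cataldo, L. Migliorini, The perverse filtration and
the Lefschetz hyperplane theorem, Ann. of Math. 171 (2010).

\bibitem{weil} P. Deligne, La conjecture de Weil II, Publ. Math. IH\'ES 52
(1980).

\bibitem{green} M. Green, A new proof of the explicit Noether--Lefschetz
theorem, J. Differential Geom. 27 (1988).

\bibitem{ks} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds},
Springer, 1990.

\bibitem{kollar} J. Koll\'ar, Higher direct images of dualizing sheaves I,
II, Ann. of Math. 123 and 124 (1986).

\bibitem{laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I},
Springer, 2004.

\bibitem{lm} A. F. Lopez, C. Maclean, Explicit Noether--Lefschetz for
arbitrary threefolds, Math. Proc. Cambridge Philos. Soc. 143 (2007).

\bibitem{nagel} J. Nagel, Effective bounds for Hodge-theoretic connectivity,
J. Algebraic Geom. 11 (2002).

\bibitem{nori} M. V. Nori, Algebraic cycles and Hodge theoretic
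connectivity, Invent. Math. 111 (1993).

\bibitem{otw} A. Otwinowska, Asymptotic bounds for Nori's connectivity
theorem, J. Algebraic Geom. 14 (2005).

\bibitem{par} K. H. Paranjape, Cohomological and cycle-theoretic
connectivity, Ann. of Math. 139 (1994).

\bibitem{rs} S. Raskin, G. Smith, Exceptional loci in Lefschetz theory,
arXiv:2106.10332.

\bibitem{mhp} M. Saito, Modules de Hodge polarisables, Publ. RIMS 24 (1988).

\bibitem{mhm} M. Saito, Mixed Hodge modules, Publ. RIMS 26 (1990).

\bibitem{sk} M. Saito, On Koll\'ar's conjecture, Proc. Sympos. Pure Math. 52,
Part 2 (1991).

\bibitem{suh} J. Suh, Vanishing theorems for mixed Hodge modules and
applications, J. Eur. Math. Soc. 20 (2018).

\bibitem{verdier} J.-L. Verdier, Stratifications de Whitney et th\'eor\`eme
de Bertini--Sard, Invent. Math. 36 (1976).

\bibitem{voisin} C. Voisin, Nori's connectivity theorem and higher Chow
groups, J. Inst. Math. Jussieu 1 (2002).

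\bibitem{wu} L. Wu, Vanishing and injectivity theorems for Hodge modules,
Trans. Amer. Math. Soc. 369 (2017); arXiv:1505.00881.

\end{thebibliography}
\end{document}
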